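\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{atheorem}[subsection]{Theorem}
\newtheorem{adefinition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{aremark}[subsection]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathbb V}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\Flb}{\overline{\mathbb F}_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
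\newcommand{\cW}{\mathcal W}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\OC}{\mathcal O\mathbb C}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fw}{\mathfrak w}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\proet}{\mathrm{pro\acute et}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Torsion growth for ball quotients and their branched covers]{On the growth of torsion in the homology of ball quotients and their branched covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact complex ball quotient, arithmetic or not, has a cofinal tower of finite covers in which the torsion in homology grows subexponentially and the homology over every field is asymptotically concentrated in the middle degree. The same holds for covers branched along a smooth totally geodesic divisor, and for every smooth projective surface that dominates a two-dimensional ball quotient. For the proof, we construct a Hodge--Tate period map for an arbitrary compact ball quotient, and use it to prove a vanishing theorem for wildly ramified local systems.
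\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $Y$ be a closed connected manifold, and let
\[
Y\leftarrow Y_1\leftarrow Y_2\leftarrow\cdots
\]
be a tower of connected finite Galois covers of $Y$, of degrees $d_k$. We call the tower \emph{cofinal} if every connected finite cover of $Y$ is dominated by some $Y_k$. By L\"uck's approximation theorem, the numbers $\dim H_i(Y_k,\Q)/d_k$ converge to $L^2$-Betti numbers. If $Y$ is a negatively curved K\"ahler manifold with residually finite fundamental group and the tower is cofinal, then the limit vanishes outside the middle degree by a theorem of Gromov, \cite{Gromov}.

For aspherical manifolds of even dimension, L\"uck conjectured that the homology over any field behaves in this way, and that $\log|H_i(Y_k,\Z)_{\tors}|=o(d_k)$ in all degrees, \cite[Conjecture 10.1]{Luck}; see Bergeron--Venkatesh, \cite{BV}, for congruence covers of arithmetic manifolds. Avramidi, Okun and Schreve, \cite{AOS}, showed that asphericity alone is not enough for such conclusions, so a proof has to use the geometry of $Y$. There are positive results on torsion in low degrees for non-uniform lattices, \cite{ABFG}, and in degree one for lattices of higher rank, \cite{Slutsky}. For Shimura varieties, a theorem of Scholze, \cite{ScholzeTorsion}, controls the cohomology modulo $p$ in $p$-adic towers. Caraiani and Scholze, \cite{CS}, proved for many compact unitary Shimura varieties that the part of the cohomology which is generic for the Hecke algebra is torsion-free and lies in the middle degree.

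This paper treats compact ball quotients and their ramified covers. Here a \emph{ball quotient} is the quotient $X$ of the unit ball in $\mathbb C^n$ by a torsion-free cocompact lattice $\Gamma\subset PU(n,1)$. We do not assume that $\Gamma$ is arithmetic, so there are no Hecke operators, and we have no family of abelian varieties over $X$ to work with.

Fix a triangulation of $Y$ and lift it to each finite cover $Y'$. Declaring the simplices orthonormal gives a metric on $H_i(Y',\mathbb R)$. The covolume $R_i(Y')$ of the image of $H_i(Y',\Z)$ is called the \emph{regulator}, cf.~\cite{BV,BSV}. We prove the following result.

\begin{atheorem}\label{main}
Let $X$ be a ball quotient of dimension $n\geq 2$, and let $f:Y\to X$ be a surjective morphism from a smooth connected projective variety of dimension $n$. Assume that one of the following holds.
\begin{enumerate}
\item[(A)] The map $f$ is finite, and \'etale over the complement of a smooth totally geodesic divisor of $X$, which may be empty.
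\item[(B)] One has $n=2$.
\end{enumerate}
Then $Y$ has a cofinal tower of finite Galois covers $Y_k$, of degrees $d_k$, with the following properties.
\begin{enumerate}
\item For all $i$, one has $\log|H_i(Y_k,\Z)_{\tors}|=o(d_k)$.
\item Uniformly in the field $F$,
\[
\lim_{k\to\infty}\frac{\dim_F H_i(Y_k,F)}{d_k}=
\begin{cases}(-1)^n\chi(Y)& i=n,\\ 0& i\neq n.\end{cases}
\]
\item For all $i\neq n$, one has $\log R_i(Y_k)=o(d_k)$.
\end{enumerate}
\end{atheorem}

\begin{aremark}
Taking $Y=X$, the theorem applies to the cocompact non-arithmetic lattices of \cite{DM} and \cite{DPP}. Case (A) includes the negatively curved K\"ahler manifolds of Stover and Toledo, \cite{ST}, which are not homotopy equivalent to locally symmetric spaces. In case (B), the branch curve is arbitrary. For related results on Betti numbers of real hyperbolic manifolds and their branched covers, see \cite{AOS2,FpSinger}.
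\end{aremark}

\begin{aremark}
We obtain the growth predicted by L\"uck along a tower that we construct; we prove nothing about arbitrary towers. The groups $\pi_1(Y_k)$ have trivial intersection exactly when $\pi_1(Y)$ is residually finite, as it is for $Y=X$.
\end{aremark}

\begin{aremark}
If a finite cover of $Y$ has a finite Albanese map, one can study such questions through abelian covers, using generic vanishing, \cite{GL,BSS}, and the work of L\^e, \cite{Le}. Our argument needs no holomorphic $1$-forms. For example, it applies to all smooth ramified covers of fake projective planes.
\end{aremark}

\begin{aremark}
By the Lefschetz hyperplane theorem, case (B) gives (1) and (2) in degree $i=1$ for a smooth connected projective variety of any dimension that maps onto a two-dimensional ball quotient.
\end{aremark}

The covers that we use are controlled by the following class of characters. Put $N=n+1$, $K=GL_N(\Z_p)$ and $K_m=1+p^mM_N(\Z_p)$. Every character of the abelian group $K_a/K_{2a}$ has the form
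\[
\psi_\xi(g)=\zeta^{\tr(\xi(g-1))/p^a},\qquad \xi\in M_N(\Z_p),
\]
where $\zeta$ is a fixed primitive $p^a$-th root of unity in the coefficient field.

\begin{adefinition}
The matrix $\xi$, and the character $\psi_\xi$, are called \emph{elliptic} if the characteristic polynomial of $\xi$ is irreducible modulo $p$.
\end{adefinition}

\textbf{The strategy.} Sublinear growth of the Betti numbers modulo each prime does not bound the order of the torsion. We need an exact vanishing theorem, valid modulo all primes $\ell\neq p$ at once, on a large direct summand of the chain complex. The summand will be cut out by elliptic characters.

To prove vanishing, we regard $Y$ as a $p$-adic analytic variety. On a small $p$-adic ball, the local system attached to $\psi_\xi$ becomes the Kummer sheaf of a linear function, and such a sheaf has no cohomology unless it is constant. The slope of the linear function is governed by a $1$-form $\sigma_\xi$ on a profinite cover of $Y$. We find an ample divisor which avoids the zeros of $\sigma_\xi$. Restriction to this divisor is then zero on cohomology. By the Lefschetz theorem, it is also injective below the middle degree. Thus $\sigma_\xi$ has the role played by holomorphic $1$-forms in \cite{GL}.

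\textbf{The main steps.} After passing to a finite cover, we may assume that $\Gamma\subset SU(n,1)$. Then $X$ carries a uniformizing Higgs bundle $(\cE,\theta)$ of rank $N$, and an ample line bundle $\omega$ whose $N$-th power is the canonical bundle. For each prime $p$, we fix an isomorphism $\mathbb C\cong\Qpb$.

\begin{atheorem}\label{HT intro}
For infinitely many primes $p$, there is a $\Z_p$-local system $\T$ of rank $N$ on $X$ whose $p$-adic Higgs bundle is $(\cE,\theta)$. On the $K$-torsor $X_\infty=\varprojlim_m X_m$ of bases of $\T$, there is a $K$-equivariant period map
\[
\pi_{HT}:X_\infty\to\PP^n
\]
which pulls $\cO(1)$ back to $\omega$.
\end{atheorem}

For Shimura varieties of Hodge type, the period map is due to Scholze, \cite{ScholzeTorsion}, and was refined in \cite{CS}. For curves, Xu and Zhu, \cite{XZ}, have recently constructed such a map from the uniformizing Higgs bundle. Our construction uses rigidity instead. It combines a theorem of Petrov, \cite{Petrov}, with a counting argument of the kind introduced by Esnault and Groechenig, \cite{EG}.

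The form $\sigma_\xi$ is obtained by pairing $\xi$ with the Higgs field, which on $X_\infty$ becomes the geometric Sen operator studied by Pan, \cite{Pan}. In Section~\ref{sec:balls} we relate it to the monodromy of $\T$ on small balls, and in Section~\ref{sec:zeros} we locate its zeros. This is where (A) or (B) is needed. The ample divisor comes from a semiampleness theorem of Witaszek, \cite{Witaszek}. The outcome is the following.

\begin{atheorem}\label{vanishing intro}
Let $f:Y\to X$ be as in Theorem~\ref{main} and $\T$ as in Theorem~\ref{HT intro}. If $a$ is sufficiently large, then for all primes $\ell\neq p$ and all elliptic characters $\psi$ of $K_a/K_{2a}$,
\[
H^i(Y\times_XX_{2a},\Flb)[\psi]=0\qquad\text{for } i\neq n.
\]
\end{atheorem}

The proportion of elliptic characters is bounded below independently of $p$. Using many primes $p$ together, we therefore control almost the whole chain complex, and a determinant estimate deals with the remainder.

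\textbf{Notation and conventions.} We write $C$ for the completion of $\Qpb$, normalize $|p|=p^{-1}$, and fix an isomorphism $\Z_p(1)\cong\Z_p$. Complex varieties are viewed over $\Qpb$ through the chosen isomorphism. The letter $\Omega$ denotes a complete algebraically closed extension of $C$. We write $S^{\an}$ for the Berkovich space of $S_C$, and $\cH(y)$ for the completed residue field at a point $y$. For a tower $S_\infty=\varprojlim S_m$ of finite covers of a projective variety, $|S_\infty|$ is the compact space $\varprojlim S_m^{\an}$. For $z=(z_m)\in|S_\infty|$, the field $\cH(z)$ is the completion of $\bigcup_m\cH(z_m)$.

\section{The Hodge--Tate period map of a ball quotient}\label{sec:HT}

Here we prove Theorem~\ref{HT intro}, and establish an affineness property of the period map.

\subsection{Recollections on $p$-adic Higgs bundles}\label{recollections}

Let $S$ be a smooth projective variety of dimension $d$ over $\Qpb$. On the pro-\'etale site of $S_C$ one has the completed structure sheaf $\Oh$ and the period sheaf $\OC=\mathrm{gr}^0\cO\mathbb B_{\dR}$. The latter carries a Higgs field with kernel $\Oh$. We say that a $\Z_p$-local system $\T$ is \emph{associated} with a nilpotent Higgs bundle $(\cG,\theta)$ if we are given an isomorphism
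\[
\T\otimes_{\Z_p}\OC\cong\cG\otimes_{\cO}\OC
\]
compatible with the Higgs fields. Then $\T\otimes\Oh$ is the kernel of the Higgs field on the right-hand side. We need the following facts from \cite[\S\S 5--8]{ScholzeRigid} and \cite[Theorem 2.1]{LZ}.

A de Rham local system on a model of $S$ over a finite extension of $\Q_p$ is associated with the graded of its filtered flat bundle. Its \'etale cohomology and the de Rham cohomology of this flat bundle agree after tensoring with $B_{\dR}$. Being associated is compatible with pullback and with tensor operations, and it implies
\begin{equation}\label{H0}
H^0(S,\T)\otimes C=H^0(S_{C,\proet},\T\otimes\Oh)=H^0(S_C,\cG)^{\theta=0}.
\end{equation}
The first equality comes from the primitive comparison theorem, which also shows that a section of $\Oh$ on a pro-finite \'etale cover of $S$ is constant on each connected component.

A \emph{chart} is an affinoid $U\subset S_C$, together with a basis of $\cG|_U$ and a map $(T_1,\dots,T_d)$ to the torus $\{|T_i|=1\}$ which is a composite of rational embeddings and finite \'etale maps. Finitely many charts cover $S_C$. Let $\widetilde U\to U$ be the $GL_N(\Z_p)\times\Z_p^d$-torsor parametrizing a basis of $\T$, here of rank $N$, and compatible $p$-power roots of the $T_i$. It is affinoid perfectoid, so functions from finite levels are dense in $\Oh(\widetilde U)$. On $\widetilde U$, the sheaf $\OC$ is a polynomial algebra over $\Oh$ in $d$ variables, on which $\Z_p^d$ acts by translations. Setting these variables to zero gives a matrix $P\in GL_N(\Oh(\widetilde U))$ which identifies $\cG\otimes\Oh$ with $\T\otimes\Oh$. Writing $\theta=\sum\theta_i\dlog T_i$, and choosing the sign of the $\Z_p^d$-action suitably, one has
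\begin{equation}\label{period}
P(z\cdot(g,\kappa))=g^{-1}P(z)\exp\Big(\sum_i\kappa_i\theta_i\Big),\qquad (g,\kappa)\in GL_N(\Z_p)\times\Z_p^d .
\end{equation}

The following lemma is well known; we include the short proof.

\begin{lemma}\label{semistable}
If $(\cG,\theta)$ is associated with some $\T$, then no $\theta$-stable subsheaf of $\cG$ has positive degree.
\end{lemma}

\begin{proof}
Suppose that $\cF$ is such a subsheaf, of rank $r$. On a general complete intersection curve $B$, the line bundle $\cA=\det\cF|_B$ is ample. As $\theta$ is nilpotent, it kills the image of $\cA\to\bigwedge^r\cG|_B$. We get a nonzero map $\cA\otimes\Oh\to\bigwedge^r\T\otimes\Oh$, and hence a nonzero section $s$ of $\cA^{-1}\otimes\Oh$ on the cover of $B$ trivializing $\T$. For $j\geq1$ and $t\in H^0(B,\cA^{j})$, the function $s^jt$ is constant on each connected component and has a zero there. So it vanishes. Taking $\cA^j$ globally generated gives $s=0$, a contradiction.
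\end{proof}

\subsection{The uniformizing local system}

Let $X$ be a ball quotient of dimension $n\geq2$, and assume that $\Gamma$ has been lifted to $SU(n,1)$. One of the two standard representations of $SU(n,1)$ gives a complex variation of Hodge structure $\mathbb S$ on $X$ whose Higgs bundle has the form
\[
\cE=\cL\oplus\cM,\qquad \theta:T_X\xrightarrow{\ \sim\ }\Hom(\cM,\cL)\subset\End(\cE).
\]
Here $\cL$ is a line bundle, and $\omega=\cL^{-1}$ is ample. The local system $\mathbb S$ is irreducible with trivial determinant, so $(\cE,\theta)$ is stable with trivial determinant, \cite{Simpson}. By Weil's rigidity theorem, \cite{Weil}, one has $H^1(X,\End^0\mathbb S)=0$, where $\End^0$ denotes the trace zero part.

\begin{prop}\label{existence}
For infinitely many $p$, there is a $\Z_p$-local system $\T$ on $X$ associated with $(\cE,\theta)$. If a finite group of automorphisms of $X$ preserves the isomorphism class of $\mathbb S$, one can arrange that it preserves the isomorphism class of $\T$.
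\end{prop}

\begin{proof}
Let $\cR$ be the set of isomorphism classes of complex local systems $\V$ of rank $N$ with trivial determinant, $\End(\V)=\mathbb C$ and $H^1(X,\End^0\V)=0$. It contains $\mathbb S$. Each member gives an open orbit in $\Hom(\Gamma,SL_N)$, so $\cR$ is finite, and all its members have models over $\cO_E[1/M]$ for some number field $E\subset\mathbb C$ and integer $M$. Enlarging $E$ and $M$, we may assume that the given finite group permutes these models up to isomorphism. Let $p\nmid M$ be totally split in $E$. Each member of $\cR$ then gives a $\Z_p$-local system on $X$.

Choose a model $X_L$, with a rational point, over a finite extension $L$ of $\Q_p$. The Galois group of $L$ preserves the three conditions defining $\cR$, so after enlarging $L$ it fixes the isomorphism class of each corresponding representation $\rho$ over $\Q_p$. Thus each Galois conjugate $\rho^\tau$ is obtained from $\rho$ by conjugating with a unique $A_\tau\in PGL_N(\Q_p)$. The homomorphism $\tau\mapsto A_\tau$ is continuous, since the orbit map of $\rho$ is an immersion. It lifts to $SL_N(\Q_p)$ on an open subgroup. Hence, for $L$ large, every member of $\cR$ descends to $X_L$.

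By \cite[Theorem 1]{Petrov}, a $\Qpb$-local system on $X_L$ whose geometric endomorphisms are scalars becomes de Rham after a twist by a character of $\Gal(\Qpb/L)$. Such a twist does not change the local system on $X$. So each $\V\in\cR$ gives a filtered flat bundle $D(\V)$ of rank $N$ on $X$, whose graded is associated with $\V$.\footnote{If the twist has coefficients in $E'\subset\Qpb$, we take the summand of $D_{\dR}\otimes_L\Qpb$ on which $E'$ acts through its given embedding.} Apply the de Rham comparison theorem to $\det\V$ and $\End^0\V$. It shows that the complex local system of flat sections of $D(\V)$ again lies in $\cR$. It also gives isomorphisms
\[
\Hom(\V,\V')\otimes B_{\dR}\cong\Hom_\nabla(D(\V),D(\V'))\otimes B_{\dR},
\]
compatible with composition. If $D(\V)\cong D(\V')$ as flat bundles, then some composite $\V\to\V'\to\V$ is a nonzero scalar, and so $\V\cong\V'$. Thus $D$ is an injective self-map of the finite set $\cR$, and there is a unique $\V$ for which $D(\V)$ is the flat bundle of $\mathbb S$. Let $\T$ be its $\Z_p$-model. Uniqueness gives the assertion about automorphisms.

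It remains to identify the Higgs bundle $\cG=\mathrm{gr}\,D(\V)$. We argue as in \cite{Simpson2}. Let $F$ be the filtration of $D(\V)$, and $F_H$ the complex Hodge filtration. Take $s$ maximal with $F_H^i\subset F^{i+s}$ for all $i$. The identity then induces a nonzero map of Higgs bundles $\cE\to\cG$. If it were not injective, its image would have positive degree by stability of $\cE$, contradicting Lemma~\ref{semistable}. Since both bundles have rank $N$ and trivial determinant, the map is an isomorphism.
\end{proof}

\subsection{The period map}\label{period map}

Fix $p$ and $\T$ as in Proposition~\ref{existence}. Let $X_m\to X$ be the $K/K_m$-torsor of bases of $\T/p^m$, which need not be connected, and let $X_\infty=\varprojlim X_m$. The subbundle $\cL$ is killed by $\theta$, so on $X_\infty$ it gives a line subbundle
\[
x=\cL\otimes\Oh\subset\T\otimes\Oh=\Oh^N .
\]
Equivalently, we get sections $x_1,\dots,x_N$ of $\omega\otimes\Oh$ without common zero, on which $K$ acts linearly. They define $\pi_{HT}$, and Theorem~\ref{HT intro} follows. By the Ax--Sen--Tate theorem, \cite{Ax}, the value of a section of $\Oh$ at $z\in|X_\infty|$ lies in $\cH(z)$. Its absolute value is continuous in $z$, as one checks on the covers $\widetilde U$. In particular, $\pi_{HT}:|X_\infty|\to\PP^{n,\an}$ is continuous.

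For a tangent vector $v$, the endomorphism $\theta(v)$ commutes with the Higgs field. It therefore induces an endomorphism $\Theta(v)$ of $\Oh^N$, which in a chart is $P\theta(v)P^{-1}$. This gives an isomorphism
\begin{equation}\label{Theta}
\Theta:T_X\otimes\Oh\xrightarrow{\ \sim\ }\Hom(\Oh^N/x,\,x)\subset M_N(\Oh).
\end{equation}
At a point, we also write $x$ for a generator of the line $x$. The image of $\Theta$ then consists of the matrices $\varphi\otimes x$, where $\varphi$ is a linear form with $\varphi(x)=0$.

\begin{lemma}\label{geodesic}
Let $Z\subset X$ be a smooth totally geodesic divisor, and let $z\in|X_\infty|$ lie over $Z$. There is a decomposition $\Q_p^N=W\oplus W'$ with $\dim W'=1$ such that, at $z$, one has $x\in W\otimes\cH(z)$ and
\[
\Theta(T_Z)=\{\varphi\otimes x\mid \varphi(x)=0,\ \varphi(W')=0\}.
\]
\end{lemma}

\begin{proof}
We may assume that $Z$ is connected. The Higgs bundle $\cE|_Z$ is the sum of a stable Higgs bundle of rank $n$ containing $\cL$ and a line bundle with zero Higgs field, both of degree zero. Its endomorphism algebra over $C$ is thus $C\times C$. Let $u$ be the idempotent of rank one. It satisfies $u\cL=0$ and $\theta(v)u=0$ for $v\in T_Z$. By \eqref{H0}, $u$ is an element of $\End(\T|_Z)\otimes C$. As $n\geq2$, it is the only idempotent of rank one, so it is defined over $\Q_p$. Let $W$ and $W'$ be its kernel and image at $z$. This gives the inclusion ``$\subset$'', and both sides have dimension $n-1$.
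\end{proof}

\subsection{An affine open subset}

For Shimura varieties of Hodge type, the period map is affine in a suitable sense, \cite{ScholzeTorsion}, and this is what forces concentration in one degree in \cite[\S 6.1]{CS}. We need a version of this property for $X$. Give $\omega$ the metric for which $\max_i|x_i|=1$ at every point of $|X_\infty|$. It is $K$-invariant, so it descends to each $X_m$.

\begin{prop}\label{affine}
Let $\lambda$ be a linear form with coefficients in $\overline{\Z}_p$. There are an integer $m$ and a closed subscheme $D\subset X_m$ with affine complement such that $|\lambda(x)|<1$ on the preimage of $D$ in $|X_\infty|$.
\end{prop}

\begin{proof}
At each point of $|X_\infty|$ we can approximate the $x_i$ by sections from a finite level, and the approximation persists on a neighbourhood. By compactness, we find $m$, a finite affinoid cover $(U_\alpha)$ of $X_m$, and sections $x_{i,\alpha}\in\omega(U_\alpha)$ with $|x_{i,\alpha}-x_i|\leq|p|$ over $U_\alpha$. We may assume that these data and $\lambda$ are defined over a finite extension $L$ of $\Q_p$.

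By Raynaud's theory, there is a normal projective flat model $\fX$ of $X_m$ over $\cO_L$ on which all the rational subsets
\[
U_{\alpha,i}=\{|x_{j,\alpha}|\leq|x_{i,\alpha}|\text{ for all }j\}\subset U_\alpha
\]
come from open formal subschemes. The section $x_{i,\alpha}$ has norm $1$ on $U_{\alpha,i}$. By normality and formal GAGA, these sections are local generators of a line bundle $\cW$ on $\fX$ extending $\omega$. Modulo $p$, the $x_{i,\alpha}$ glue to sections $\bar x_i$ which generate $\cW$ on the special fibre $\fX_s$.

By \cite[Theorem 1.2]{Witaszek}, a line bundle on a proper $\cO_L$-scheme is semiample if it is semiample on both fibres. So there are a proper surjection $g:\fX\to\fX'$ with $g_*\cO=\cO$ and an ample line bundle $\cA$ on $\fX'$ with $g^*\cA=\cW^{j}$ for some $j\geq1$. Since $\omega$ is ample, $g$ is an isomorphism on generic fibres. The fibres of $g$ are geometrically connected, so the finite part of the Stein factorization of $\fX_s\to\fX'_s$ is a universal homeomorphism. Hence a $p$-power of $\lambda(\bar x)^j$ descends to $\fX'_s$. By Serre vanishing, a further power lifts to a section $t$ of a power of $\cA$ on $\fX'$. Let $D$ be the zero scheme of $t$ on $X_m$. Its complement is affine, and $t$ has norm $1$ wherever $|\lambda(x)|=1$.
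\end{proof}

\section{Monodromy on small balls}\label{sec:balls}

In this section, $Y$ is any smooth projective variety of pure dimension $d\geq1$ with a morphism $f:Y\to X$, and $Y_\infty=Y\times_XX_\infty$. For $\eta\in M_N(\Z_p)$, define a $1$-form on $Y_\infty$ by
\[
\sigma_\eta(v)=\tr\big(\eta\,\Theta(df(v))\big).
\]
We will show that the monodromy of $\T$ on a ball of radius $|p|^k$ has size $O(|p|^k)$, and that $\sigma_\eta$ gives a matching lower bound in the direction $\eta$.

\subsection{Balls}\label{balls}

Fix a finite cover of $X_C$ by charts. Choose a flat projective model $\mathcal Y\subset\PP^M_{\cO_C}$ of $Y_C$ on which the preimage of each chart comes from an open formal subscheme. For $y\in Y(\Omega)$ and $k\geq1$, let $B(y,k)\subset Y_\Omega^{\an}$ be the affinoid of points congruent to $y$ modulo $p^k$ in $\PP^M$. It maps into a single chart. These balls are the geometric fibres of a compact analytic domain $\Delta_k\subset(Y\times Y)^{\an}$ under the first projection.

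Write $\B_k$ for the closed $d$-dimensional polydisc of radius $|p|^k$ over $\Omega$. As $Y$ is smooth and quasicompact, the implicit function theorem applies uniformly. There is thus a $k_0$ such that, for all $\Omega$ and $y$, a suitable choice of $d$ affine coordinates centred at $y$ identifies $B(y,k)$ isometrically with $\B_k$ for all $k\geq k_0$.

A given finite \'etale cover of $Y$ splits over all the balls $B(y,k)$ once $k$ is large. Indeed, its two pullbacks to $Y\times Y$ are isomorphic along the diagonal, hence on an open neighbourhood of it, and by compactness this neighbourhood contains some $\Delta_k$.

For $z\in Y_\infty(\Omega)$ above $y$, let $M(z,k)\subset K$ be the monodromy group of $\T$ on $B(y,k)$ in the basis $z$. Equivalently, it is the stabilizer of the connected component through $z$ of the preimage of $B(y,k)$ in $Y_\infty$.

\subsection{The upper bound}

We use repeatedly that, for $j\geq1$ and $r<1$, the function $1+u$ has a $p^j$-th root on the closed disc $|u|\leq r$ if and only if $r<|p|^{j+1/(p-1)}$. This is read off from the binomial series.

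\begin{lemma}\label{linear}
Let $j,s\geq1$ satisfy $2s\geq j+2$, and consider a $\mu_{p^j}$-torsor on $\B_k$.
\begin{enumerate}
\item On $\B_{k+s}$, it is the torsor of $p^j$-th roots of $1+l$, for a linear form $l$ of norm $<1$.
\item Let $\ell\neq p$, and let $\cG$ be the rank one $\Flb$-local system obtained from the torsor and a character of $\mu_{p^j}$. Then either $\cG$ is constant on $\B_{k+s}$, or $R\Gamma(\B_{k+s},\cG)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Line bundles on $\B_k$ are trivial, so the torsor comes from a unit $u$ with $u(0)=1$. Then $u-1$ has norm $<1$. Let $l$ be its linear part. On $\B_{k+s}$ one has $|u/(1+l)-1|<|p|^{2s}\leq|p|^{j+2}$, so $u/(1+l)$ is a $p^j$-th power. This proves (1).

After a linear change of coordinates, $l$ is a multiple of the first coordinate. The preimage of a closed disc under a nonconstant polynomial is a disjoint union of closed discs. So the total space of the torsor over $\B_{k+s}$ is a disjoint union of polydiscs, and its $\Flb$-cohomology lies in degree $0$. As $R\Gamma(\B_{k+s},\cG)$ is a direct summand of this cohomology, (2) follows.
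\end{proof}

\begin{prop}\label{upper}
There is a constant $c\geq k_0$ such that $M(z,k)\subset K_{k-c}$ for all $k>c$ and all $z$.
\end{prop}

\begin{proof}
Choose $c\geq k_0$ such that $M(z,c)\subset K_7$ for all $z$. We show that $M(z,c+i)\subset K_{i+4}$ for all $i\geq0$. This is clear for $i\leq3$. Assume it for $i$ and $i+3$. Each coordinate of
\[
K_{i+4}/K_{i+8}\cong M_N(\Z/p^4)
\]
gives a $\mu_{p^4}$-torsor on $\B_{c+i}$. By Lemma~\ref{linear} with $j=4$ and $s=3$, its restriction to $\B_{c+i+3}$ is defined by some $1+l$. The assertion for $i+3$ says that $1+l$ is a $p^3$-th power there, so $l$ has norm $<|p|^{3+1/(p-1)}$. On $\B_{c+i+4}$ the norm of $l$ is smaller by a factor $|p|$, and so $1+l$ is a $p^4$-th power. This is the assertion for $i+4$.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{lower}
Let $\eta\in M_N(\Z_p)$, and let $A\subset|Y_\infty|$ be a compact set on which $\sigma_\eta$ has no zero. There is a constant $c'$ such that for all $k\geq c'$ and all $z\in Y_\infty(\Omega)$ lying over $A$, some $g\in M(z,k)$ satisfies
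\[
|\tr(\eta(g-1))|\geq|p|^{k+c'}.
\]
\end{prop}

We first isolate the Galois-theoretic input. Let $F$ be the completion of $\Omega(t)$ for the Gauss norm, let $G$ be its absolute Galois group, and let $\widehat{\overline F}$ be its completed algebraic closure. For $u\in F^\times$, let $\kappa_u:G\to\Z_p$ be the Kummer character.

\begin{lemma}\label{tate}
Let $u_1,\dots,u_n$ be invertible analytic functions on the circle $|t|=1$, let $a_i\in\Omega$, and write $\sum a_i\dlog u_i=b\dlog t$ with $b\in F$. Suppose that $q\in\widehat{\overline F}$ and $\epsilon>0$ satisfy
\[
\Big|\delta(q)-q-\sum_ia_i\kappa_{u_i}(\delta)\Big|\leq\epsilon\qquad\text{for all }\delta\in G.
\]
Then $|b|\leq p^3\epsilon$.
\end{lemma}

\begin{proof}
On the circle, $H^1_{\proet}(\Oh(1))$ is isomorphic to the module of $1$-forms, and the Kummer class of a unit $u$ corresponds to $\dlog u$, by \cite[Proposition 3.23, Lemma 3.24]{ScholzeSurvey}. So $\sum a_i\kappa_{u_i}-b\kappa_t$ is a coboundary. After changing $q$, we have $|\delta(q)-q-b\kappa_t(\delta)|\leq\epsilon$ for all $\delta$.

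Let $F_\infty$ be the completion of $F(t^{1/p^\infty})$. The group $\ker\kappa_t$ moves $q$ by at most $\epsilon$. By Ax's estimate, \cite{Ax}, there is $q'\in F_\infty$ with $|q-q'|\leq p^3\epsilon$. The elements $t^\alpha$ with $\alpha\in\Z[1/p]\cap[0,1)$ form an orthonormal basis of $F_\infty$ over $F$. The coefficient of $t^0$ is therefore a $G$-invariant projection $F_\infty\to F$ of norm $1$. Choose $\delta$ with $\kappa_t(\delta)=1$, and apply this projection to $\delta(q')-q'-b$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lower}]
All estimates below are for $k\to\infty$, uniformly in $\Omega$ and $z$. Let $y$ be the image of $z$ in $Y$, and let $U$ be a chart into which $B(y,k_0)$ maps. Lift $z$ to a point $\tilde z$ of $\widetilde U$, and put
\[
P_0=P(\tilde z),\qquad a_i=\tr(\eta P_0\theta_i(y)P_0^{-1}).
\]
The matrices $P_0^{\pm1}$ and the numbers $a_i$ are bounded, and $\sigma_\eta(z)$ is the value of $\sum a_i\dlog T_i$ at $y$. By compactness of $A$, there is $c_0>0$ such that this covector has a coefficient of absolute value $\geq c_0$ in the coordinates of $\B_{k_0}$. Say it is the first one. Pull everything back along the disc
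\[
t\mapsto(p^kt,0,\dots,0)\in B(y,k),\qquad|t|\leq1.
\]
Then $\sum a_i\dlog T_i=b\dlog t$ with $|b|\geq c_0|p|^k$.

The Gauss point of this disc gives an $\widehat{\overline F}$-point of $B(y,k)$. Lift it to a point $z'$ of $\widetilde U\times_UB(y,k)$ in the connected component of $\tilde z$. The action of $G$ on $z'$ is described by a map $\rho:G\to M(z,k)$ and by the characters $\kappa_i=\kappa_{T_i}$. Since $\theta_i\theta_j=0$, formula \eqref{period} gives
\begin{equation}\label{cocycle}
\delta(P(z'))=\rho(\delta)^{-1}P(z')\Big(1+\sum_i\kappa_i(\delta)\theta_i\Big).
\end{equation}
We have $\rho(\delta)-1=O(|p|^k)$ by Proposition~\ref{upper}. We also have $\kappa_i(\delta)=O(|p|^k)$, because $T_i/T_i(y)=1+O(|p|^k)$ on $B(y,k)$. Moreover, $\theta_i=\theta_i(y)+o(1)$.

Write $P(z')=(1+Q)P_0$. We claim that $Q=o(1)$. Given $\epsilon>0$, approximate $P$ to within $\epsilon$ by a matrix of functions on a finite level of $\widetilde U$. By the estimates just given, this level splits over $B(y,k_1)$, for some $k_1$ depending only on $\epsilon$. A bounded function on $B(y,k_1)$ varies by $O(|p|^{k-k_1})$ on $B(y,k)$, and the claim follows.

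As $G$ fixes $P_0$, equation \eqref{cocycle} now gives
\[
\delta(Q)-Q=-(\rho(\delta)-1)+\sum_i\kappa_i(\delta)P_0\theta_i(y)P_0^{-1}+o(|p|^k).
\]
Multiply by $\eta$ and take traces. Lemma~\ref{tate}, with $q=\tr(\eta Q)$, yields
\[
c_0|p|^k\leq|b|\leq p^3\max\Big(\sup_{\delta}|\tr(\eta(\rho(\delta)-1))|,\ o(|p|^k)\Big).
\]
This proves the proposition.
\end{proof}

\section{The zeros of $\sigma_\xi$}\label{sec:zeros}

From now on, $f:Y\to X$ satisfies (A) or (B) on each connected component of $Y$. Our aim in this section is to show that, for elliptic $\xi$, the periods of the zeros of $\sigma_\xi$ stay away from a hyperplane.

\subsection{Statement, and the totally geodesic case}

\begin{prop}\label{zeros}
Let $\xi$ be elliptic. There is a linear form $\lambda$ with coefficients in $\overline\Z_p$ such that $|\lambda(x)|=1$ at every zero of $\sigma_\xi$ in $|Y_\infty|$.
\end{prop}

\begin{proof}
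It is enough to show that the period $x$ of each zero reduces to a closed point of $\PP^n_{\overline\F_p}$. Indeed, the residue classes of closed points are open in $\PP^{n,\an}$ and the zero set is compact. So only finitely many closed points occur, and we can lift a hyperplane that avoids them.

Let $z\in|X_\infty|$ be the image of a zero. Note that $\tr(\xi(\varphi\otimes x))=\varphi(\xi x)$. If $df$ is an isomorphism at the zero, then \eqref{Theta} shows that $x$ is an eigenvector of $\xi$. As $\xi$ has distinct eigenvalues, $x\in\PP^n(\Qpb)$.

In case (A), it remains to consider $z$ over the branch divisor $Z$. Since $Z$ is smooth and $Y$ is normal, $f$ has the local form $(w_1,\dots,w_n)\mapsto(w_1^e,w_2,\dots,w_n)$. Hence the image of $df$ contains $T_Z$. By Lemma~\ref{geodesic}, $\xi x$ lies in the span of $x$ and $W'$. In other words, $x$ is an eigenvector of the composite
\[
W\xrightarrow{\ \xi\ }W\oplus W'\to W .
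\]
Its eigenvalue $\mu$ has degree at most $n$ over $\Q_p$, so it is not an eigenvalue of $\xi$. Thus $\xi-\mu$ embeds the $\mu$-eigenspace of the composite into the line spanned by $W'$. This eigenspace is therefore a line, and again $x\in\PP^n(\Qpb)$.

In case (B), generic smoothness gives a curve $B\subset X$ and a finite set $S\subset X$ such that $f$ is \'etale over $X\setminus B$, the curve $B\setminus S$ is smooth, and the image of $df$ contains $T_B$ at all points over $B\setminus S$. Suppose that the reduction of $x$ is not closed. By the above, $z$ lies over a point $y\in B^{\an}$. The residue field of $\cH(y)$ must be transcendental over $\overline\F_p$, so $y$ is of type $2$; in particular it is not in $S$. Let $v$ be a generator of $T_B\otimes\cH(y)$, and let $\fw\subset\mathfrak{sl}_3(\Q_p)$ be the smallest subspace with $\Theta(v)\in\fw\otimes\cH(z)$. As $\tr(\xi\Theta(v))=0$, the matrix $\xi$ is orthogonal to $\fw$ for the trace form. Lemmas~\ref{subalgebra} and~\ref{sl3} below give a contradiction.
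\end{proof}

\subsection{Arbitrary branch curves}

We keep the notation from the last paragraph of the proof.

\begin{lemma}\label{subalgebra}
The subspace $\fw$ is a Lie subalgebra.
\end{lemma}

\begin{proof}
Let $H\subset K$ be the stabilizer of $z$, with Lie algebra $\fh$. It acts on $\cH(z)$ over $\cH(y)$, and $h\in H$ sends the matrix $\Theta(v)$ to $h^{-1}\Theta(v)h$. So $\fw$ is stable under $H$, and $[\fh,\fw]\subset\fw$. It suffices to prove that $\fw\subset\fh$. This is an instance of Sen's principle that the Sen operator lies in the Lie algebra of the monodromy group. We deduce it from Section~\ref{sec:balls}, applied to the normalization $B'$ of $B$.

Let $\bar z$ be a geometric point above $z$, with image $\bar y\in B'(\Omega)$. Choose a rational function $t$ on the component of $B'$ containing $y$ whose reduction at $y$ is transcendental. For large $k$, one has $|t-t(\bar y)|<1$ on $B(\bar y,k)$. So this ball maps into the fibre of $t$ over the Gauss point of $\PP^{1,\an}$. The fibre is finite and the ball is connected, so the ball maps to $y$. For the same reason, the component through $\bar z$ of its preimage in the tower maps to $z$. Therefore $M(\bar z,k)\subset H$.

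Let $\eta\in M_3(\Z_p)$ be orthogonal to $\fh$. For $g\in M(\bar z,k)$, Proposition~\ref{upper} gives $g-1=\log g+O(|p|^{2k})$, so $\tr(\eta(g-1))=O(|p|^{2k})$. By Proposition~\ref{lower} with $A=\{z\}$, this forces $\tr(\eta\Theta(v))=0$. Hence $\Theta(v)\in\fh\otimes\cH(z)$.
\end{proof}

\begin{lemma}\label{sl3}
Let $\fw\subset\mathfrak{sl}_3(\Q_p)$ be a Lie subalgebra orthogonal to an elliptic matrix $\xi$. If $\fw\otimes\Omega$ contains a nonzero matrix $\varphi\otimes x$, then $x\in\PP^2(C)$.
\end{lemma}

\begin{proof}
As $\xi$ is not scalar, $\fw\neq\mathfrak{sl}_3$. Let $V$ be the Zariski closure over $C$ of the point $(x,\varphi)$ in the product of the projective plane and its dual. It is irreducible, and $\varphi'\otimes x'\in\fw_C$ for all $(x',\varphi')\in V(C)$. Assume that the first projection of $V$ is not constant.

Suppose that the second projection is constant. Then $\fw_C$ contains $\varphi\otimes\ker\varphi$. Orthogonality shows that $\xi$ preserves $\ker\varphi$, so $\varphi$ is an eigenvector of the transpose of $\xi$. The Galois group of $\Q_p$ permutes the three eigenlines transitively and preserves $\fw_C$. Thus, in an eigenbasis of $\xi$, the algebra $\fw_C$ contains all off-diagonal elementary matrices. These generate $\mathfrak{sl}_3$, a contradiction.

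So neither projection is constant. The vectors $x'$ then span a space of dimension at least $2$, and so do the forms $\varphi'$; hence these spaces do not annihilate each other. Two general points of $V$ therefore satisfy $\varphi_1(x_2)\varphi_2(x_1)\neq0$. Put $W=\langle x_1,x_2\rangle$ and $W'=\ker\varphi_1\cap\ker\varphi_2$. Then $C^3=W\oplus W'$, and the two matrices $\varphi_i\otimes x_i$ generate $\mathfrak{sl}(W)\subset\fw_C$. Orthogonality gives $(\xi-\mu)W\subset W'$ for some scalar $\mu$. It follows that $W$ contains an eigenvector of $\xi$. Dually, the annihilator of $W'$ contains an eigenvector of the transpose of $\xi$. As the conjugates of such an eigenvector span the whole space, neither $W$ nor $W'$ is defined over $\Q_p$.

On the other hand, an irreducible subalgebra of $\mathfrak{sl}_3$ is semisimple, hence of dimension $3$ or $8$. Since $\mathfrak{sl}(W)\subset\fw_C\neq\mathfrak{sl}_3$, the algebra $\fw_C$ is reducible. Its only possible proper nonzero invariant subspaces are $W$ and $W'$. So one of them is the unique invariant subspace of its dimension, and is defined over $\Q_p$. This is a contradiction.
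\end{proof}

\section{Torsion in the homology of finite covers}

We now prove the vanishing theorem, in a form which allows several primes to be used at once, and deduce Theorem~\ref{main}.

\subsection{The elliptic part of the cohomology}

The following contains Theorem~\ref{vanishing intro}.

\begin{thm}\label{vanishing}
There is an integer $a_0$, depending only on $f:Y\to X$ and $\T$, with the following property. Let $a\geq a_0$, let $\ell\neq p$, and let $Y'\to Y$ be a torsor under a finite solvable group of order prime to $p$. Then, for every elliptic character $\psi$ of $K_a/K_{2a}$,
\[
H^i(Y'\times_XX_{2a},\Flb)[\psi]=0\qquad\text{for }i\neq n.
\]
\end{thm}

The proof studies a ramified sheaf on a tube around the diagonal, a device familiar from the ramification theory of Abbes and Saito, \cite{AS}.

\begin{proof}
The inverse of an elliptic character is elliptic, so by Poincar\'e duality it suffices to treat $i<n$. The set of elliptic matrices is compact. We may therefore fix an elliptic $\eta$, and find an $a_0$ which works for all $\psi=\psi_\xi$ with $\xi$ in some neighbourhood of $\eta$.

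Choose $\lambda$ for $\eta$ by Proposition~\ref{zeros}, and then $D\subset X_m$ by Proposition~\ref{affine}. Put $S=Y\times_XX_m$, and let $D_S\subset S$ be the preimage of $D$. The form $\sigma_\eta$ has no zero on the compact preimage $A\subset|Y_\infty|$ of $D_S$. Apply Section~\ref{sec:balls} to $S$, regarding $Y_\infty$ as an open and closed subset of $S\times_XX_\infty$. We obtain constants $c$ and $c'$. If $\xi\equiv\eta$ modulo $p^{c+c'+1}$, then by Proposition~\ref{upper} the conclusion of Proposition~\ref{lower} holds for $\xi$ as well, for large $k$. Put $k=\lfloor 7a/4\rfloor$, and take $a\geq m$ so large that
\[
2(k-a-c)\geq a+2,\qquad c'\leq k,\qquad k+c'<2a .
\]

Let $\cG$ be the rank one local system on $Y'\times_XX_a$ whose cohomology is the $\psi$-part in question, and let $\cK$ be its pushforward to $S$. We claim that
\begin{equation}\label{acyclic}
R\Gamma(B(y,k),\cK)=0\qquad\text{for all }y\in D_S(\Omega).
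\end{equation}
Over $B(y,a+c)$, the cover $X_a$ splits by Proposition~\ref{upper}. So does $Y'$, since a polydisc has no nontrivial cyclic covers of degree prime to $p$. On this ball, $\cK$ is thus a direct sum of rank one local systems of order dividing $p^a$. The monodromy of each is the restriction of $\psi_\xi^{\pm1}$ to $M(z,a+c)$, for some $z$ lying over $A$. By Proposition~\ref{lower} and the inequality $k+c'<2a$, this character is nontrivial on $M(z,k)$. Now Lemma~\ref{linear}, with $j=a$ and $s=k-a-c$, gives \eqref{acyclic}.

Let $\Delta=\Delta_k\cap(D_S\times S)^{\an}$, with projections $p_1$ to $D_S^{\an}$ and $p_2$ to $S^{\an}$. The map $p_1$ is compact, so the stalks of $Rp_{1*}p_2^*\cK$ are the cohomology of its geometric fibres, \cite[Theorem 5.3.1]{Berkovich}. These fibres are the balls in \eqref{acyclic}. Hence $R\Gamma(\Delta,p_2^*\cK)=0$. The inclusion of $D_S^{\an}$ in $S^{\an}$ is the diagonal map into $\Delta$ followed by $p_2$. By the comparison between algebraic and analytic \'etale cohomology, \cite[\S 7]{Berkovich}, the restriction map
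\[
H^i(S,\cK)\to H^i(D_S,\cK)
\]
is therefore zero for all $i$.

Finally, the map $f_m:S\to X_m$ is finite, or is a generically finite map of surfaces. In both cases it is semismall, so $Rf_{m*}\cK[n]$ is perverse. As $X_m\setminus D$ is affine, Artin vanishing gives $H^i_c(S\setminus D_S,\cK)=0$ for $i<n$. The restriction map is thus injective for $i<n$, and the theorem follows.
\end{proof}

\subsection{A determinant estimate}

Let $C_\bullet$ be the chain complex of a finite simplicial complex, with the simplices as an orthonormal basis and with regulators $R_i$. Let $M\geq1$ bound the operator norms of the differentials. Let $\Sigma$ be a finite set of primes, and let $\Lambda$ be the ring obtained from $\Z$ by inverting them.

\begin{lemma}\label{determinant}
Let $e$ be a self-adjoint idempotent endomorphism of the complex $C_\bullet\otimes\Lambda$, of total rank $r$. Assume that $(1-e)C_\bullet\otimes\F_\ell$ is exact outside degree $n$ for all $\ell\notin\Sigma$.
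\begin{enumerate}
\item If the characteristic of $F$ is not in $\Sigma$, then $\sum_{i\neq n}\dim H_i(C_\bullet\otimes F)\leq r$.
\item For all $i$, the prime-to-$\Sigma$ part of $|H_i(C_\bullet)_{\tors}|^2$ is at most $M^{2r}$.
\item For $i\neq n$, the prime-to-$\Sigma$ parts of the numerator and denominator of the rational number $R_i^2$ are at most $M^{2r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $\Lambda$, the complex is the orthogonal direct sum of $eC_\bullet$ and $(1-e)C_\bullet$. In particular, $eC_\bullet$ consists of unimodular lattices. By the universal coefficient theorem, the homology of $(1-e)C_\bullet$ is free and lies in degree $n$. This gives (1), and shows that $t_i=|H_i(eC_\bullet)_{\tors}|$ is the prime-to-$\Sigma$ part of $|H_i(C_\bullet)_{\tors}|$.

Let $Z_i\subset eC_i$ be the cycles, and $B_i\subset eC_i$ the saturation of the boundaries. For any complex of lattices, the square of the regulator is the discriminant of the cycles divided by that of the saturated boundaries. So, for $i\neq n$, we have $R_i^2=\disc Z_i/\disc B_i$ up to $\Lambda^\times$.

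Let $D_i$ be the product of the nonzero eigenvalues of $\partial^*\partial$ on $eC_i\otimes\Q$. It is rational and an algebraic integer, hence a positive integer, and $D_i\leq M^{2r}$. If $\partial$ has rank $j$ on $eC_i$, then, up to a unit,
\[
\textstyle\bigwedge^j\partial=t_{i-1}\langle v,\cdot\,\rangle u,
\]
where $u$ generates $\bigwedge^jB_{i-1}$ and $v$ generates $\bigwedge^j(Z_i^\perp)$. By unimodularity, $Z_i^\perp$ and $Z_i$ have the same discriminant up to a unit. Thus
\[
D_i=t_{i-1}^2\,\disc(B_{i-1})\,\disc(Z_i)\qquad\text{up to }\Lambda^\times.
\]
All three factors lie in $\Lambda$, so the prime-to-$\Sigma$ part of each divides $D_i$. This proves (2) and (3).
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $s$ be the number of simplices in the fixed triangulation of $Y$. There is an $M\geq1$ which bounds the norms of the differentials on all finite covers of $Y$. As $Y$ has only countably many connected finite covers, it is enough to prove the following. Given a connected finite Galois cover $Y_0\to Y$ and $\epsilon>0$, there is a connected finite Galois cover $Y'\to Y$ which dominates $Y_0$, of degree $d$, such that
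\begin{equation}\label{goal}
\begin{gathered}
\log|H_i(Y',\Z)_{\tors}|\leq2\epsilon sd\log M\quad\text{for all } i,\\
|\log R_i(Y')|\leq2\epsilon sd\log M\quad\text{for } i\neq n,\\
\sum_{i\neq n}\dim H_i(Y',F)\leq\epsilon sd\quad\text{for all fields } F.
\end{gathered}
\end{equation}
The assertion about $H_n(Y',F)$ then follows from $\chi(Y')=d\chi(Y)$.

By Selberg's lemma, the preimage of $\Gamma$ in $SU(n,1)$ has a torsion-free normal subgroup of finite index. It defines a Galois cover $X'\to X$ to which Section~\ref{sec:HT} applies, and $\Gal(X'/X)$ preserves the isomorphism class of $\mathbb S$. Enlarging $Y_0$, we may assume that $Y_0\to X$ lifts to $X'$. Conditions (A) and (B) pass to $Y_0\to X'$, and to all finite \'etale covers of $Y_0$.

There are at least $p^N/2N$ monic irreducible polynomials of degree $N$ over $\F_p$. Each is the characteristic polynomial of $|GL_N(\F_p)|/(p^N-1)$ matrices, and $|GL_N(\F_p)|\geq p^{N^2}/4$. So the proportion of elliptic characters of $K_a/K_{2a}$ is at least $1/8N$, for all $p$ and $a$. Choose $b$ with $(1-1/8N)^b\leq\epsilon$. Choose two disjoint sets $\Sigma_1$, $\Sigma_2$ of $b$ primes each, as in Proposition~\ref{existence} for $X'$ and the group $\Gal(X'/X)$. For $p\in\Sigma_1\cup\Sigma_2$, let $X'_{p,m}$ denote the resulting covers of $X'$. Put
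\[
Y(a)=Y_0\times_{X'}\prod_{p\in\Sigma_1\cup\Sigma_2}X'_{p,2a},
\]
where the product is fibred over $X'$. The connected components of $Y(a)$ are isomorphic covers of $Y$. They are Galois over $Y$, because the local systems $\T$ are preserved by $\Gal(X'/X)$.

Let $e_p$ be the sum of the projectors onto the elliptic characters of $K_a/K_{2a}$ at $p$. The set of these characters is stable under taking powers prime to $p$. So $e_p$ lies in $\Z[1/p][K_a/K_{2a}]$, and acts as a self-adjoint idempotent on the chain complex of $Y(a)$. For fixed $p$, the map
\[
Y_0\times_{X'}\prod_{q\neq p}X'_{q,2a}\to Y_0\times_{X'}\prod_{q\neq p}X'_{q,1}
\]
is a torsor under a nilpotent group of order prime to $p$, and its target does not depend on $a$. By Theorem~\ref{vanishing}, we can therefore fix $a$ so large that
\[
e_pH_i(Y(a),\F_\ell)=0
\]
for all $p\in\Sigma_1\cup\Sigma_2$, all $\ell\neq p$ and all $i\neq n$.

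For $j=1,2$, the idempotent $e=\prod_{p\in\Sigma_j}(1-e_p)$ now satisfies the hypothesis of Lemma~\ref{determinant} with $\Sigma=\Sigma_j$. The product of the groups $K_a/K_{2a}$ acts freely on the simplices, so $e$ has rank at most $\epsilon s\deg(Y(a)/Y)$. Every prime lies outside $\Sigma_1$ or outside $\Sigma_2$. In particular, a positive integer is at most the product of its prime-to-$\Sigma_1$ and prime-to-$\Sigma_2$ parts. The two applications of Lemma~\ref{determinant} thus give \eqref{goal} for $Y(a)$. Dividing by the number of connected components gives \eqref{goal} for any component $Y'$.
\end{proof}

\begin{thebibliography}{ABFG21}

\bibitem[ABFG21]{ABFG}
M.~Abert, N.~Bergeron, M.~Fr\k{a}czyk and D.~Gaboriau, \emph{On homology torsion growth}, arXiv:2106.13051.

\bibitem[AOS21]{AOS}
G.~Avramidi, B.~Okun and K.~Schreve, \emph{Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. \textbf{226} (2021).

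\bibitem[AOS24]{AOS2}
G.~Avramidi, B.~Okun and K.~Schreve, \emph{$L^2$-Betti numbers of branched covers of hyperbolic manifolds}, arXiv:2412.09508.

\bibitem[AS11]{AS}
A.~Abbes and T.~Saito, \emph{Ramification and cleanliness}, Tohoku Math. J. \textbf{63} (2011).

\bibitem[Ax70]{Ax}
J.~Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra \textbf{15} (1970).

\bibitem[Ber93]{Berkovich}
V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993).

\bibitem[BSS18]{BSS}
B.~Bhatt, C.~Schnell and P.~Scholze, \emph{Vanishing theorems for perverse sheaves on abelian varieties, revisited}, Selecta Math. \textbf{24} (2018).

\bibitem[B\c{S}V16]{BSV}
N.~Bergeron, M.~H.~\c{S}eng\"un and A.~Venkatesh, \emph{Torsion homology growth and cycle complexity of arithmetic manifolds}, Duke Math. J. \textbf{165} (2016).

\bibitem[BV13]{BV}
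N.~Bergeron and A.~Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu \textbf{12} (2013).

\bibitem[CS17]{CS}
A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).

\bibitem[DM86]{DM}
P.~Deligne and G.~D.~Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986).

\bibitem[DPP16]{DPP}
M.~Deraux, J.~R.~Parker and J.~Paupert, \emph{New non-arithmetic complex hyperbolic lattices}, Invent. Math. \textbf{203} (2016).

\bibitem[EG20]{EG}
H.~Esnault and M.~Groechenig, \emph{Rigid connections and $F$-isocrystals}, Acta Math. \textbf{225} (2020).

\bibitem[FpS26]{FpSinger}
\emph{The $\mathbb F_p$-Singer conjecture for hyperbolic manifolds}, preprint, arXiv:2612.35185.

\bibitem[GL87]{GL}
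M.~Green and R.~Lazarsfeld, \emph{Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. \textbf{90} (1987).

\bibitem[Gro91]{Gromov}
M.~Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. \textbf{33} (1991).

\bibitem[L\^e13]{Le}
T.~T.~Q.~L\^e, \emph{Growth of regulators in finite abelian coverings}, arXiv:1212.6777.

\bibitem[L\"uc15]{Luck}
W.~L\"uck, \emph{Survey on approximating $L^2$-invariants by their classical counterparts: Betti numbers, torsion invariants and homological growth}, arXiv:1501.07446.

\bibitem[LZ17]{LZ}
R.~Liu and X.~Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. \textbf{207} (2017).

\bibitem[Pan22]{Pan}
L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi \textbf{10} (2022).

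\bibitem[Pet23]{Petrov}
A.~Petrov, \emph{Geometrically irreducible $p$-adic local systems are de Rham up to a twist}, Duke Math. J. \textbf{172} (2023); arXiv:2012.13372.

\bibitem[Sch12]{ScholzeSurvey}
P.~Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics (2012).

\bibitem[Sch13]{ScholzeRigid}
P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013); corrigendum, \textbf{4} (2016).

\bibitem[Sch15]{ScholzeTorsion}
P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. \textbf{182} (2015).

\bibitem[Sim92]{Simpson}
C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992).

\bibitem[Sim10]{Simpson2}
C.~Simpson, \emph{Iterated destabilizing modifications for vector bundles with connection}, Contemp. Math. \textbf{522} (2010).

\bibitem[Slu26]{Slutsky}
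R.~Slutsky, \emph{Sparse random covers and growth of torsion in first homology}, arXiv:2608.05037.

\bibitem[ST21]{ST}
M.~Stover and D.~Toledo, \emph{Residual finiteness for central extensions of lattices in $\mathrm{PU}(n,1)$ and negatively curved projective varieties}, arXiv:2108.12404.

\bibitem[Wei64]{Weil}
A.~Weil, \emph{On discrete subgroups of Lie groups II}, Ann. of Math. \textbf{75} (1962); \emph{Remarks on the cohomology of groups}, Ann. of Math. \textbf{80} (1964).

\bibitem[Wit24]{Witaszek}
J.~Witaszek, \emph{Relative semiampleness in mixed characteristic}, Duke Math. J. \textbf{173} (2024); arXiv:2106.06088.

\bibitem[XZ26]{XZ}
D.~Xu and X.~Zhu, \emph{$p$-adic representations for rank-two nilpotent Higgs bundles}, arXiv:2611.39643.

\end{thebibliography}

\end{document}
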